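\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\mt}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ae}{\mathcal{A}_\varepsilon}
\newcommand{\Eb}{E_{\mathrm b}}
\newcommand{\Ei}{E_{\mathrm i}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\data}{data}

\begin{document}
\title[Gradient bounds up to the boundary]{Gradient bounds up to the boundary for nonuniformly parabolic and elliptic Dirichlet problems with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

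\begin{abstract}
We consider the Cauchy--Dirichlet and Dirichlet problems for equations with $(p,q)$-growth on $C^{1,\beta}$ domains, with coefficients that are only $\alpha$-H\"older continuous in space. Let $\alpha_*=\min\{\alpha,2\beta/(1+\beta)\}$. We show that a $\gamma$-H\"older continuous solution has bounded gradient up to the boundary if $q<p+\alpha_*/(1-\gamma)$, and that a globally Lipschitz solution exists if $q\leq p+\alpha_*$. This extends nonuniformly elliptic Schauder theory to the boundary. Linear growth is included: the Dirichlet problem for $\mu$-elliptic integrals is always solvable in the Lipschitz class if and only if $\mu\leq1+\alpha_*$.
\end{abstract}
\maketitle

\section{\bf Introduction}\label{s1}
This paper concerns the Cauchy--Dirichlet problem
\begin{equation}\label{par}
u_t-\dv\A(z,Du)=0\ \text{ in }\Omega_T\coloneqq\Omega\times(0,T),\qquad u=g\ \text{ on }\partial_{\rm par}\Omega_T,
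\end{equation}
and its stationary version
\begin{equation}\label{ell}
-\dv\A(x,Du)=0\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega.
\end{equation}
Here $z=(x,t)$, $u$ is scalar and $\Omega\subset\mr^n$, $n\geq2$, is a bounded domain. The Carath\'eodory vector field $\A$ satisfies
\begin{equation}\label{str}
\left\{\begin{aligned}
&|\A(z,\xi)|\leq L(1+|\xi|)^{q-1},\\
&(\A(z,\xi)-\A(z,\zeta))\cdot(\xi-\zeta)\geq\nu(1+|\xi|+|\zeta|)^{p-k}|\xi-\zeta|^k,\\
&|\A(z,\xi)-\A(z,\zeta)|\leq L|\xi|^{q-2}|\xi-\zeta|\quad\text{if }|\xi|\geq\max\{1,2|\xi-\zeta|\},\\
&|\A(x,t,\xi)-\A(y,t,\xi)|\leq L|x-y|^\alpha(1+|\xi|)^{q-1},
\end{aligned}\right.
\end{equation}
with $0\leq p\leq q$, $q\geq1$, $k\geq2$, $\alpha\in(0,1]$ and $0<\nu\leq L$. No continuity in time is required. Typical examples are
\begin{equation}\label{models}
|\xi|^{p-2}\xi+a(z)|\xi|^{q-2}\xi\qquad\text{and}\qquad|\xi|^{p-2}\xi+a(z)|\xi_1|^{q-2}\xi_1e_1,
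\end{equation}
where $p>1$, $k=\max\{p,2\}$, $a\geq0$ is bounded and $\alpha$-H\"older continuous in $x$, and $q\geq2$ in the second example. The first is the double phase field. The second is nonuniformly elliptic even at a fixed point $z$. The choice $q=1$, $p=2-\mu$ covers $\mu$-elliptic integrals with linear growth.

For differentiable coefficients, the solvability of \eqref{ell} is a classical subject. One bounds the gradient at the boundary with barriers, and then in the whole domain by differentiating the equation; see Serrin \cite{Serrin} and, for less regular boundaries, Lieberman \cite{Lie86}. At linear growth, Beck--Bul\'i\v{c}ek--Maringov\'a \cite{BBM} characterized the autonomous radial integrands which have Lipschitz minimizers on all smooth domains; on the power scale their condition is $\mu\leq2$. For H\"older coefficients neither step is available, because $\dv\A(x,Dw)$ is only a distribution even if $w$ is smooth. The global Schauder estimates of Giaquinta--Giusti \cite{GG} and Lieberman \cite{Lie88} require uniform ellipticity, or else a global gradient bound known in advance.

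In the interior, the elliptic question was answered by De Filippis--Mingione \cite{DM23,DM25} within Marcellini's framework of $(p,q)$-growth \cite{Mar}. They proved Schauder estimates under the condition
\begin{equation}\label{DMgap}
\frac qp<1+\frac\alpha n;
\end{equation}
see \cite{DF25} for the history of the problem and \cite{DDH} for nearly linear growth. Up to the boundary, integrability estimates are known for H\"older coefficients \cite{BO,Koch}. The boundary Lipschitz estimates of \cite{BDMS,DP,Strunk} concern convex domains and do not cover H\"older coefficients. For parabolic equations with $(p,q)$-growth, the gradient bounds of \cite{BDM,DF20,SS,Oh2} are local and use a derivative of the coefficients in $x$, while the interior Schauder theory of Antonini \cite{Ant} assumes a bounded ellipticity ratio. To our knowledge, no gradient bound up to the boundary has been available for the class \eqref{str} with $\alpha<1$ and $p<q$.

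Our starting point is an interpolation effect. Baroni--Colombo--Mingione \cite{BCM} proved that $\gamma$-H\"older continuous minimizers of double phase integrals are regular when $q<p+\alpha/(1-\gamma)$, and conjectured that this reflects a general principle. Following \cite{KKM,KO,CGK}, Oh \cite{Oh} obtained interior higher integrability for parabolic double phase equations when $q\leq p+\alpha/(1-\gamma)$ and $q<p+1$. The key step in \cite{Oh} is that an oscillation bound for $u$ ties the radius $\varrho$ to the gradient level $\lambda$:
\begin{equation}\label{key}
\varrho\lesssim\lambda^{-\frac1{1-\gamma}},\qquad\text{and hence}\qquad\varrho^\alpha\lambda^q\lesssim\lambda^p .
\end{equation}
Our aim is to turn \eqref{key} into a substitute for barriers, and so to solve \eqref{par} and \eqref{ell}.

Concerning the boundary data, we assume for some $\beta\in(0,1]$ that
\begin{equation}\label{bd}
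\partial\Omega\in C^{1,\beta},\qquad\|g\|\coloneqq\|g\|_{W^{1,\infty}(\mr^n\times(0,T))}+\sup_t[Dg(\cdot,t)]_{C^{0,\beta}(\mr^n)}<\infty,
\end{equation}
and we put
$$
\alpha_*\coloneqq\min\Big\{\alpha,\frac{2\beta}{1+\beta}\Big\}.
$$
In problem \eqref{ell} all functions are regarded as constant in time, with $T=1$.

\begin{definition}
A weak solution to \eqref{par} is a function $u\in C([0,T];L^2(\Omega))$ with $u-g\in L^q(0,T;W_0^{1,q}(\Omega))$ and $u(\cdot,0)=g(\cdot,0)$ which satisfies the equation in the sense of distributions. A weak solution to \eqref{ell} is a distributional solution $u\in g+W_0^{1,q}(\Omega)$.
\end{definition}

For $\gamma\in[0,1]$ we use the spatial seminorm
$$
[u]_\gamma\coloneqq\sup_t\sup_{x,y\in\Omega,\,x\neq y}\frac{|u(x,t)-u(y,t)|}{|x-y|^\gamma},
$$
and we abbreviate
$$
\data\coloneqq(n,p,q,k,\alpha,\beta,\nu,L,\Omega,T,\|g\|),\qquad\data_\gamma\coloneqq(\data,\gamma,[u]_\gamma).
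$$
The first result is a global gradient bound of H\"older interpolative type.

\begin{theorem}\label{thmA}
Assume \eqref{str} and \eqref{bd}. Let $u$ be a weak solution to \eqref{par} or \eqref{ell} such that
\begin{equation}\label{gap}
[u]_\gamma<\infty\qquad\text{and}\qquad q<p+\frac{\alpha_*}{1-\gamma}
\end{equation}
for some $\gamma\in(0,1)$. Then $\|Du\|_{L^\infty(\Omega_T)}\leq c(\data_\gamma)$.
\end{theorem}

The next result makes no assumption on the solution and includes the borderline gap.

\begin{theorem}\label{thmB}
Assume \eqref{str}, \eqref{bd} and $\A(z,0)=0$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $q\leq p+\alpha_*$, then \eqref{par} has exactly one weak solution, and it satisfies $\|Du\|_{L^\infty(\Omega_T)}\leq c(\data)$.
\item If $q\leq p+\alpha_*$ or $q<p+\alpha_*p/n$, then the same holds for \eqref{ell}.
\item In {\rm(ii)}, suppose also that $\A(x,\cdot)\in C^1(\mr^n\setminus\{0\})$ and that, for some $p_0>1$ and every $R>0$, there is $c_R$ with
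\begin{equation}\label{locell}
\partial_\xi\A(x,\xi)\zeta\cdot\zeta\geq c_R^{-1}|\xi|^{p_0-2}|\zeta|^2,\qquad|\partial_\xi\A(x,\xi)|\leq c_R|\xi|^{p_0-2}
\end{equation}
for $0<|\xi|\leq R$. Then $u\in C^{1,\beta_0}(\overline\Omega)$ for some $\beta_0>0$.
\end{enumerate}
\end{theorem}

At linear growth this gives a complete answer. For $\mu>1$, consider integrands with $F(x,\cdot)\in C^2(\mr^n)$, $F(x,0)=0$, $\partial_\xi F(x,0)=0$ and, for some $0<\nu\leq L$,
\begin{equation}\label{lin}
\begin{gathered}
|\partial_\xi F(x,\xi)|\leq L,\qquad|\partial_\xi F(x,\xi)-\partial_\xi F(y,\xi)|\leq L|x-y|^\alpha,\\
\nu(1+|\xi|)^{-\mu}I\leq\partial^2_\xi F(x,\xi)\leq L(1+|\xi|)^{-1}I .
\end{gathered}
\end{equation}

\begin{theorem}\label{thmC}
Let $n\geq2$, $\mu>1$ and $\alpha,\beta\in(0,1]$. The following are equivalent.
\begin{enumerate}[label=\rm(\alph*)]
\item $\mu\leq1+\min\{\alpha,\frac{2\beta}{1+\beta}\}$.
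\item For all $\Omega$ and $g$ as in \eqref{bd} and all such $F$, the integral $\int_\Omega F(x,Dw)\,dx$ has a Lipschitz continuous minimizer in $g+W_0^{1,1}(\Omega)$.
\end{enumerate}
In that case the minimizer is unique and lies in $C^{1,\beta_0}(\overline\Omega)$ for some $\beta_0>0$.
\end{theorem}

For superlinear growth, the parabolic gap bounds are optimal on smooth domains in every dimension.

\begin{theorem}\label{thmD}
Let $p>1$, $\alpha\in(0,1]$, $\gamma\in(0,1)$ and $q=p+\alpha/(1-\gamma)$. There are $\A$, $\Omega$ and $g$ satisfying \eqref{str}, $\A(z,0)=0$ and \eqref{bd} with $\beta=1$, such that \eqref{par} has a weak solution with $[u]_\gamma<\infty$ and $Du\notin L^\infty(\Omega_T)$.
\end{theorem}

\begin{remark}
We have $\alpha_*=\alpha$ as soon as $\beta\geq\alpha/(2-\alpha)$, in particular for $\beta=\alpha$. Theorem \ref{thmB} then gives global Schauder regularity in the whole range \eqref{DMgap}, and in a larger range when $p\leq n$. Theorem \ref{thmD} shows that equality cannot be allowed in \eqref{gap}, although it is allowed for higher integrability in \cite{Oh}. Every $q>p+\alpha$ occurs in Theorem \ref{thmD} for some $\gamma$, so the range in Theorem \ref{thmB}\,{\rm(i)} cannot be enlarged when $p>1$ and $\alpha_*=\alpha$.
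\end{remark}

\begin{remark}
The exponent $2\beta/(1+\beta)$ comes from the boundary alone. We prove that it is optimal for $q=1$ and make no such claim for $q>1$. Nor do we claim its sufficiency as new for differentiable coefficients, where barriers as in \cite{Lie86} apply.
\end{remark}

We outline the proof. The failure of $u$ to be $\lambda$-Lipschitz is measured by an excess $E(\lambda)$, first relative to the boundary and then between arbitrary points. This order follows the Haar--Rad\'o principle \cite[Chapter 1]{Giusti}, and the second excess is the quantity familiar from the Ishii--Lions method \cite{IL}. As the equation cannot be evaluated at a maximum point, we replace each supremum by an exponential integral with a large parameter $K$. The coefficients then have to be compared only at gradients of size $\lambda$ and on the length scale $r=1/(K\lambda)$. For $K\approx1/E(\lambda)$ this is the radius in \eqref{key}. When $r^{\alpha_*}\lambda^{q-p}$ is small, the integral decays like a high power of $\lambda$. A slight increase of $\lambda$ therefore reduces the excess, which in turn reduces the radius. Iterating, we find that the excess vanishes at a finite slope. The qualitative regularity of $u$ enters only through a logarithm, and this is why the case $q=p+\alpha_*$ can be reached.

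Section \ref{s2} contains notation and auxiliary lemmas. The boundary and interior excess are estimated in Sections \ref{s3} and \ref{s4}. Section \ref{s5} provides the counterexamples, and the theorems are proved in Section \ref{s6}.

\section{\bf Preliminaries}\label{s2}
Condition \eqref{str}$_2$ becomes weaker as $k$ grows, so we assume $k>\max\{q,n\}$. We fix an even smooth mollifier $\phi\geq0$ supported in $B_1$ and write $\phi_\rho=\rho^{-n}\phi(\cdot/\rho)$. We also fix a defining function $d\in C^{1,\beta}(\mr^n)$ with $|Dd|\leq1$,
$$
d=0\ \text{ and }\ |Dd|\geq c^{-1}\ \text{ on }\partial\Omega,\qquad c^{-1}\dist(\cdot,\partial\Omega)\leq d\leq\dist(\cdot,\partial\Omega)\ \text{ in }\Omega .
$$
We regard $\Omega$ as a subset of the torus $\mt=\mr^n/R_0\mathbb Z^n$ with $R_0=4\operatorname{diam}\Omega$, whose distance agrees with the Euclidean one on $\Omega$. After cutting $g$ off away from $\overline\Omega$, we may assume that $g$ is periodic in $x$.

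In order to prove existence, we work with the regularized fields
$$
\Ae(z,\xi)\coloneqq\A(z,\xi)+\varepsilon|\xi|^{k-2}\xi,\qquad H(\lambda)\coloneqq\lambda^p+\varepsilon\lambda^k,\qquad\varepsilon\in[0,1].
$$
Let $m=q$ if $\varepsilon=0$ and $m=k$ otherwise, so that $|\Ae(z,\xi)|\leq c(1+|\xi|)^{m-1}$.

\emph{Standing assumptions.} In Sections \ref{s2}--\ref{s4} and Subsection \ref{s61}, $u$ is a weak solution to \eqref{par} or \eqref{ell}, with $\Ae$ and $m$ in place of $\A$ and $q$ in the definition. For some $\gamma\in[0,1)$ and $\gamma_0\in(0,1]$ we assume that $[u]_\gamma<\infty$ and
$$
M\coloneqq2+[u]_{\gamma_0}+\iint_{\Omega_T}(1+|Du|)^m\,dz<\infty .
$$
Constants $c\geq1$ may depend on $\data_\gamma$ and $\gamma_0$, but never on $M$ or $\varepsilon$. In particular $\|u\|_{L^\infty}\leq c$.

The two excess functions are
\begin{align*}
\Eb(\lambda)&\coloneqq\sup\big\{|u-g|(x,t)-\lambda d(x):\ x\in\overline\Omega,\ t\in[0,T]\big\},\\
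\Ei(\lambda)&\coloneqq\sup\big\{u(x,t)-u(y,t)-\lambda|x-y|:\ x,y\in\overline\Omega,\ t\in[0,T]\big\}.
\end{align*}
Both are nonnegative and nonincreasing. The next lemma is our form of \eqref{key}.

\begin{lemma}\label{lem:osc}
For $\lambda\geq1$ we have $\Eb(\lambda)+\Ei(\lambda)\leq c\lambda^{-\gamma/(1-\gamma)}$.
\end{lemma}
\begin{proof}
With $\varrho=d(x)$ or $\varrho=|x-y|$, the expressions in the suprema are at most $c\varrho^\gamma-\lambda\varrho$. This is positive only if $\varrho\leq c\lambda^{-1/(1-\gamma)}$.
\end{proof}

\begin{lemma}\label{lem:time}
Let $0<\rho\leq1$, and let $z_1,z_2\in\overline{\Omega_T}$ satisfy $|x_1-x_2|\leq\rho$ and $|t_1-t_2|\leq\rho^{k(n+2)}$. Then $|u(z_1)-u(z_2)|\leq cM\rho^{\gamma_0}$.
\end{lemma}
\begin{proof}
We may assume $x_1=x_2$ and $t_1<t_2$. If $\dist(x_1,\partial\Omega)\leq\rho$, we compare with $g$ at a nearest boundary point. Otherwise we test the equation with $\phi_\rho(x_1-\cdot)$. By H\"older's inequality, the values of $u*\phi_\rho$ at $z_1$ and $z_2$ differ by at most
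$$
c\rho^{-n-1}\int_{t_1}^{t_2}\!\!\int_\Omega(1+|Du|)^{m-1}dz\leq c\rho^{-n-1}M(t_2-t_1)^{1/m}\leq cM\rho .
$$
At both points $|u*\phi_\rho-u|\leq M\rho^{\gamma_0}$.
\end{proof}

Ellipticity will be used only through the following inequality.

\begin{lemma}\label{lem:coer}
Let $\lambda\geq1$, $0<\delta\leq1$ and $|\zeta|\leq2\lambda$. Then, for every $\xi\in\mr^n$,
$$
(\Ae(z,\xi)-\Ae(z,\zeta))\cdot(\xi-\zeta)\geq\frac{\delta^{k-1}H(\lambda)}{c\lambda}\big(|\xi-\zeta|-\delta\lambda\big).
$$
\end{lemma}
\begin{proof}
We may assume $|\xi-\zeta|>\delta\lambda$. Put $e=(\xi-\zeta)/|\xi-\zeta|$ and $\xi'=\zeta+\delta\lambda e$. Monotonicity and \eqref{str}$_2$ give
\begin{align*}
(\Ae(z,\xi)-\Ae(z,\zeta))\cdot e&\geq(\Ae(z,\xi')-\Ae(z,\zeta))\cdot e\\
&\geq\big(\nu(6\lambda)^{p-k}+2^{2-k}\varepsilon\big)(\delta\lambda)^{k-1}.
\end{align*}
It remains to multiply by $|\xi-\zeta|$.
\end{proof}

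We also need a Poincar\'e type inequality for a pair of exponentials.

\begin{lemma}\label{lem:poin}
Let $\psi\in W^{1,1}_{\rm loc}(\mr^n)\cap L^\infty(\mr^n)$, $|\zeta|\leq1$ and $N\geq1$. Set $W_\pm=e^{\pm\psi-|x|}$ and $J=(W_++W_-)|D\psi-\zeta|$. Then
$$
\min_\pm\int_{B_N}W_\pm\,dx\leq c(n)N^n\Big(1+\int_{B_N}J\,dx\Big).
$$
\end{lemma}
\begin{proof}
By symmetry we may assume that $f=e^{\psi-\zeta\cdot x}$ is at most $1$ on at least half of $B_1$. In $B_1$ we have $W_+\leq f$ and $|Df|\leq e^2J$. Poincar\'e's inequality for $(f-1)_+$ yields
$$
\int_{B_1}W_+\,dx\leq c+c\int_{B_1}J\,dx .
$$
The radial derivative of $W_+$ is at most $(|D\psi|-1)W_+\leq J$. Hence, for almost every $\theta\in S^{n-1}$ and $\frac12<\rho'<1<\rho<N$,
$$
W_+(\rho\theta)\leq W_+(\rho'\theta)+\int_{1/2}^NJ(\tau\theta)\,d\tau .
$$
Integration in $\rho'$ and $\theta$ gives $\int_{S^{n-1}}W_+(\rho\theta)\,d\theta\leq c\int_{B_1}W_+\,dx+c\int_{B_N}J\,dx$. We multiply by $\rho^{n-1}$ and integrate over $(1,N)$.
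\end{proof}

Two known results for standard growth are used in Section \ref{s6}. They are \cite[Chapter III, Theorem 1.2]{DiB} and \cite[Theorem 1]{Lie88}, specialized to data satisfying \eqref{bd}.

\begin{lemma}\label{lem:DiB}
Let $k>2$, and let $\mathcal B$ be a Carath\'eodory field with $\mathcal B(z,\xi)\cdot\xi\geq C^{-1}|\xi|^k$ and $|\mathcal B(z,\xi)|\leq C(1+|\xi|)^{k-1}$. Every bounded weak solution in $L^k(0,T;W^{1,k}(\Omega))$ to \eqref{par} for the field $\mathcal B$ is H\"older continuous on $\overline{\Omega_T}$.
\end{lemma}

\begin{lemma}\label{lem:Lie}
Let $\mathcal B(x,\xi)$ satisfy \eqref{locell} with a constant independent of $R$, together with $\mathcal B(x,0)=0$ and $|\mathcal B(x,\xi)-\mathcal B(y,\xi)|\leq C|x-y|^\alpha(1+|\xi|)^{p_0-1}$. Every bounded weak solution in $W^{1,p_0}(\Omega)$ to \eqref{ell} for the field $\mathcal B$ lies in $C^{1,\beta_0}(\overline\Omega)$ for some $\beta_0>0$.
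\end{lemma}

Finally, we fix the parameters for the next two sections. Put
$$
\sigma\coloneqq\Big(\frac{q-p}{\alpha_*}-1\Big)_+,\qquad\kappa\coloneqq\frac{k(n+1)}{\alpha_*},
$$
and consider numbers
\begin{equation}\label{adm}
1\leq\lambda_0\leq\lambda_1,\qquad N\geq N_*,\qquad K\geq N^\kappa\lambda_1^\sigma,
\end{equation}
where $N_*=N_*(\data_\gamma,\gamma_0)\geq2$ will be chosen large. For $\lambda\in[\lambda_0,\lambda_1]$ we set
$$
r\coloneqq\frac1{K\lambda},\qquad\delta\coloneqq N^{-(n+1)} .
$$
Since $r^{\alpha_*}\lambda^{q-p}\leq(\lambda^\sigma/K)^{\alpha_*}$, condition \eqref{adm} implies
\begin{equation}\label{small}
r^{\alpha_*}\lambda^{q-p}\leq\delta^k\qquad\text{and}\qquad1\leq\delta^kK\leq\frac{\delta^kH(\lambda)}{\lambda r}.
\end{equation}
The letter $\Gamma$ denotes a quantity of the form $(MK\lambda_1)^c$, where $c$ may change from line to line. Let $\rho_*=(MK\lambda_1)^{-1/\gamma_0}$, and for $z_*\in\overline{\Omega_T}$ let
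$$
Q(z_*)\coloneqq\big\{z\in\Omega_T:\ |x-x_*|<\rho_*,\ |t-t_*|<\rho_*^{k(n+2)}\big\}.
$$
By Lemma \ref{lem:time} and the regularity of $\partial\Omega$,
\begin{equation}\label{cell}
\begin{gathered}
|Q(z_*)|\geq\Gamma^{-1},\qquad|\Omega\cap B_{\rho_*}(x_*)|\geq\Gamma^{-1},\\
K\big(|u(z)-u(z_*)|+|g(z)-g(z_*)|+\lambda_1|x-x_*|\big)\leq c\quad\text{for }z\in Q(z_*).
\end{gathered}
\end{equation}
Our goal is to prove, for $E=\Eb$ and $E=\Ei$, the decay estimate
\begin{equation}\label{decay}
E(\lambda_1)\leq\Big(E(\lambda_0)-\frac N{cK}\log\frac{\lambda_1}{\lambda_0}\Big)_++\frac cK\log(MK\lambda_1).
\end{equation}

\section{\bf Decay of the boundary excess}\label{s3}

\begin{lemma}\label{lem:bdry}
There is $\lambda_{\rm b}=\lambda_{\rm b}(\data_\gamma)\geq1+\|Dg\|_{L^\infty}$ such that $\Eb$ satisfies \eqref{decay} whenever \eqref{adm} holds and $\lambda_0\geq\lambda_{\rm b}$.
\end{lemma}
\begin{proof}
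We estimate $u-g$. For $g-u$ one argues in the same way with $-u$, $-g$ and $-\Ae(z,-\xi)$.

\textbf{Step 1: the comparison function.} For $\lambda\in[\lambda_0,\lambda_1]$ let $\ell=r^{1/(1+\beta)}$, so that $\lambda\ell^{1+\beta}=1/K$. The function $\psi=g+\lambda d$ satisfies $[D\psi]_{C^{0,\beta}}\leq c\lambda$. Since $\phi$ is even,
$$
|\psi*\phi_\ell-\psi|+|\ell\,\partial_\ell(\psi*\phi_\ell)|\leq c_1\lambda\ell^{1+\beta}=c_1/K
$$
with $c_1=c_1(\data)$. Thus $w\coloneqq\psi*\phi_\ell+c_1/K$ satisfies
\begin{equation}\label{w}
\begin{gathered}
\psi\leq w\leq\psi+c/K,\qquad|\lambda\,\partial_\lambda w-\lambda d|\leq c/K,\\
|w_t|\leq c,\qquad|Dw|\leq2\lambda,\qquad|D^2w|\leq c\lambda\ell^{\beta-1}.
\end{gathered}
\end{equation}
We define
$$
f\coloneqq\big(e^{K(u-w)}-1\big)_+,\qquad Z(\lambda)\coloneqq\iint_{\Omega_T}f\,dz .
$$
The function $f$ vanishes on the lateral boundary, and also wherever $x$ lies outside $S=\{x\in\Omega:\lambda d(x)\leq\|u-g\|_{L^\infty}\}$. As $\ell\leq\lambda^{-1/2}$ and $|Dd|\geq c^{-1}$ on $\partial\Omega$, we can choose $\lambda_{\rm b}$ so large that $|Dw|\geq\lambda/c\geq1$ on $S$.

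\textbf{Step 2: the energy estimate.} Let $B=\Ae(z,Dw)$. By \eqref{str} and \eqref{w}, for $x,y\in S$,
$$
|B(x,t)-B(y,t)|\leq c\lambda^{q-p}\,\frac{H(\lambda)}\lambda\big(|x-y|^\alpha+\ell^{\beta-1}|x-y|\big).
$$
Here \eqref{str}$_3$ is used if $|Dw(x,t)-Dw(y,t)|\leq|Dw(x,t)|/2$, and \eqref{str}$_1$ otherwise. This modulus is concave, so for fixed $t$ we can extend $B$ componentwise from $S$ to $\mr^n$ with the same bound. Note that
$$
r^\alpha+\ell^{\beta-1}r=r^\alpha+r^{\frac{2\beta}{1+\beta}}\leq2r^{\alpha_*}.
$$
By \eqref{small}, the mollification $B_r=B*\phi_r$ satisfies $|B-B_r|+r|DB_r|\leq c\delta^kH(\lambda)/\lambda$. Integrating by parts in the term containing $B_r$, we get
\begin{equation}\label{b1}
\Big|\iint_{\Omega_T}B\cdot Df\,dz\Big|\leq\frac{c\delta^kH(\lambda)}\lambda\iint_{\Omega_T}\Big(|Df|+\frac fr\Big)dz .
\end{equation}

We test the equation with $f$, using Steklov averages. With $\Phi(\tau)=\int_0^\tau(e^{Ks}-1)_+\,ds$, this gives
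\begin{equation}\label{b2}
\iint_{\Omega_T}\Ae(z,Du)\cdot Df\,dz=-\Big[\int_\Omega\Phi(u-w)\,dx\Big]_{0}^{T}-\iint_{\Omega_T}w_tf\,dz\leq cZ .
\end{equation}
Indeed, the bracket is zero for \eqref{ell}. For \eqref{par} it is nonnegative, because $u\leq w$ at $t=0$.

On $\{u>w\}$ we have $Df=K(f+1)(Du-Dw)$, and $Df=0$ almost everywhere else. Lemma \ref{lem:coer} therefore gives
$$
(\Ae(z,Du)-B)\cdot Df\geq\frac{\delta^{k-1}H(\lambda)}{c\lambda}\Big(|Df|-\frac\delta r(f+1)\Big).
$$
We integrate and use \eqref{b1}, \eqref{b2} and \eqref{small} to find
$$
\iint_{\Omega_T}|Df|\,dz\leq c\delta\iint_{\Omega_T}|Df|\,dz+\frac{c\delta}r(Z+1).
$$
For large $N_*$ the first term is absorbed, so that
\begin{equation}\label{b3}
r\iint_{\Omega_T}|Df|\,dz\leq c\delta(Z+1).
\end{equation}

\textbf{Step 3: a differential inequality.} The function $Z$ is Lipschitz in $\lambda$. By \eqref{w}, for almost every $\lambda$,
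$$
-\lambda Z'=\iint_{\{u>w\}}K(f+1)\,\lambda\,\partial_\lambda w\,dz\geq\frac1r\iint_{\Omega_T}f\,d\,dz-c(Z+1).
$$
We apply Poincar\'e's inequality in the boundary strip $\{d<Nr\}$, and use $1\leq d/(Nr)$ outside it. Together with \eqref{b3} and $N\delta\leq1/N$, this yields
$$
Z\leq cNr\iint_{\Omega_T}|Df|\,dz+\frac1{Nr}\iint_{\Omega_T}f\,d\,dz\leq\frac cN(Z+1)-\frac\lambda NZ'.
$$
For large $N_*$ we obtain $\lambda Z'\leq-\frac N2(Z-1)$, and hence
\begin{equation}\label{b4}
Z(\lambda_1)\leq1+(\lambda_0/\lambda_1)^{N/2}Z(\lambda_0).
\end{equation}

Since $w\geq\psi$, we have $Z(\lambda_0)\leq ce^{K\Eb(\lambda_0)}$. Let $z_*$ be a maximum point of $u-g-\lambda_1d$. Integrating over $Q(z_*)$ and using \eqref{cell}, \eqref{w} and \eqref{b4}, we arrive at
$$
e^{K\max(u-g-\lambda_1d)}\leq\Gamma\big(Z(\lambda_1)+1\big)\leq\Gamma\big(1+(\lambda_0/\lambda_1)^{N/2}e^{K\Eb(\lambda_0)}\big).
$$
Taking logarithms and using $\log(1+e^a)\leq\log2+a_+$, we obtain \eqref{decay}.
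\end{proof}

\section{\bf Decay of the interior excess}\label{s4}
Throughout this section we assume \eqref{adm} and
\begin{equation}\label{bl}
\Eb(\lambda_*)=0\qquad\text{for some }\lambda_*\text{ with }\lambda_{\rm b}\leq\lambda_*\leq\lambda_0/4 .
\end{equation}

\subsection{\bf A nonlinear mollification}
Let $r_1=1/(K\lambda_1)$ and $\Omega'=\{x\in\Omega:\dist(x,\partial\Omega)>r_1\}$. Choose a Lipschitz function $0\leq\chi\leq1$ with compact support in $\Omega$, $\chi=1$ on $\Omega'$ and $|D\chi|\leq2/r_1$. On $\mt\times[0,T]$, the function $v\coloneqq g+\chi(u-g)$ is continuous and solves
\begin{equation}\label{veq}
v_t=\dv\big(\chi\Ae(z,Du)\big)+h,\qquad h\coloneqq(1-\chi)g_t-\Ae(z,Du)\cdot D\chi .
\end{equation}
We identify functions and sets on $\mt$ with their periodic lifts, and often omit $t$.

By \eqref{bl} we have $|v-g|\leq\lambda_*\dist(\cdot,\mt\setminus\Omega)$, and $|v-u|\leq1/K$ in $\Omega_T$. Moreover $|Dv|\leq\chi|Du|+c\lambda_1$. Since $|Dg|\leq\lambda_*$, it follows that
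\begin{equation}\label{cone}
|v(x)-v(x')|\leq\frac{\lambda_0}2|x-x'|+\frac1K\qquad\text{for all }x\notin\Omega',\ x'\in\mr^n .
\end{equation}
In problem \eqref{par}, this holds for every $x$ at time $t=0$.

For $\lambda\in[\lambda_0,\lambda_1]$ write $s=|x-y|/r$, and define
$$
P_\pm(y)\coloneqq\int_{\mr^n}e^{\pm Kv(x)-s}\,dx,\qquad\bar v\coloneqq\frac1{2K}\log\frac{P_+}{P_-},\qquad\Theta\coloneqq\sqrt{P_+P_-}.
$$
Since $|DP_\pm|\leq P_\pm/r$, we have
\begin{equation}\label{slope}
|D\bar v|\leq\lambda,
\end{equation}
however large $Dv$ may be. The weights
$$
W_\pm(x,y)\coloneqq e^{\pm K(v(x)-\bar v(y))-s},\qquad W\coloneqq W_++W_-,\qquad U\coloneqq W_+-W_-
$$
are balanced, in the sense that
\begin{equation}\label{bal}
\int_{\mr^n}W_+(x,y)\,dx=\int_{\mr^n}W_-(x,y)\,dx=\Theta(y).
\end{equation}
Let
$$
V\coloneqq(D_x+D_y)U=KW\big(Dv(x)-D\bar v(y)\big),\qquad\varphi(x)\coloneqq\int_{\mr^n}U(x,y)\,dy .
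$$
By \eqref{bal}, $\int U\,dx=0$ for every $y$. As $U$ decays exponentially in $|x-y|$, we get
\begin{equation}\label{marg}
\int_{\mr^n}V\,dx=0,\qquad\int_{\mr^n}V\,dy=D\varphi .
\end{equation}

If $\Psi(x,y,t)$ is invariant under simultaneous lattice translations of $x$ and $y$, we write
$$
\langle\Psi\rangle\coloneqq\int_0^T\!\!\int_\mt\int_{\mr^n}\Psi\,dx\,dy\,dt=\int_0^T\!\!\int_\mt\int_{\mr^n}\Psi\,dy\,dx\,dt .
$$
In this section $Z(\lambda)\coloneqq\int_0^T\!\int_\mt\Theta\,dy\,dt$. Since $v$ does not depend on $\lambda$ and $\lambda\,\partial_\lambda s=s$,
\begin{equation}\label{Z}
Z=\tfrac12\langle W\rangle,\qquad-\lambda Z'=\tfrac12\langle sW\rangle .
\end{equation}

Points outside $\Omega'$ carry little weight.

\begin{lemma}\label{lem:off}
If $x\notin\Omega'$, then $W(x,y,t)\leq ce^{-s/4}$. In problem \eqref{par} we also have $\Theta(\cdot,0)\leq c$.
\end{lemma}
\begin{proof}
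Restricting the integral to $B_r(x)$ and using \eqref{cone}, we get $P_+(y)\geq c^{-1}r^ne^{Kv(x)-s}$. Also by \eqref{cone},
$$
P_-(y)\leq e^{1-Kv(x)+s/2}\int_{\mr^n}e^{-|x'-y|/(2r)}dx'\leq cr^ne^{-Kv(x)+s/2}.
$$
Hence $W_+^2=e^{2Kv(x)-2s}P_-/P_+\leq ce^{-s/2}$, and $W_-$ is treated symmetrically. In problem \eqref{par} the argument applies to all $x$ at $t=0$, and \eqref{bal} gives the second claim.
\end{proof}

\subsection{\bf The energy and decay estimates}

\begin{lemma}\label{lem:en}
If $N_*$ is large enough, then $r\langle|V|\rangle\leq c\delta\langle(1+s)W\rangle+\Gamma$.
\end{lemma}
\begin{proof}
For functions $v$ of class $C^1$ in time, $\frac d{dt}\int_\mt\Theta\,dy=\frac K2\int_\mt v_t\varphi\,dx$. We apply this to the Steklov averages of $v$. The associated functions $\varphi$ converge uniformly and in $L^m_tW^{1,m}_x$, and the averaged fluxes converge weakly-$*$ in $L^{m'}$. Thus \eqref{veq} and \eqref{marg} give
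\begin{equation}\label{i1}
\big\langle\chi\Ae(x,t,Du)\cdot V\big\rangle=\langle hU\rangle-\frac2K\Big[\int_\mt\Theta\,dy\Big]_0^T\leq\Gamma .
\end{equation}
The inequality follows from Lemma \ref{lem:off}, since $h$ vanishes on $\Omega'$, $\|h\|_{L^1}\leq\Gamma$ and $\Theta\geq0$. For \eqref{ell} the bracket is zero.

We extend $\A(\cdot,t,\xi)$ componentwise from $\Omega$ to $\mt$ by McShane's formula. This preserves measurability and, up to a constant, \eqref{str}$_1$ and \eqref{str}$_4$. For $x\in\Omega'$, Lemma \ref{lem:coer} and \eqref{slope} give
$$
\big(\chi\Ae(x,t,Du)-\Ae(x,t,D\bar v(y))\big)\cdot V\geq\frac{\delta^{k-1}H(\lambda)}{c\lambda}\Big(|V|-\frac\delta rW\Big).
$$
For $x\notin\Omega'$, Lemma \ref{lem:off} shows that both sides are bounded in absolute value by $\Gamma(1+\mathbf 1_\Omega|Du|)^me^{-s/4}$, whose integral is at most $\Gamma$. Put
$$
B(x,y,t)\coloneqq\Ae(x,t,D\bar v(y))-\Ae(y,t,D\bar v(y)).
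$$
By \eqref{marg}, the second term of $B$ does not contribute to $\langle B\cdot V\rangle$. Together with \eqref{i1}, this gives
\begin{equation}\label{i2}
\frac{\delta^{k-1}H(\lambda)}{c\lambda}\Big\langle|V|-\frac\delta rW\Big\rangle\leq|\langle B\cdot V\rangle|+\Gamma .
\end{equation}

As a function of $x$, the field $B$ vanishes at $y$ and has $\alpha$-H\"older seminorm at most $c\lambda^{q-1}$. By \eqref{small}, its mollification $B_r$ in $x$ at scale $r$ satisfies
$$
|B-B_r|+r|D_xB_r|+\frac{|B_r|}{1+s}\leq c\lambda^{q-1}r^\alpha\leq\frac{c\delta^kH(\lambda)}\lambda .
$$
An integration by parts in $x$ gives
$$
\langle B\cdot V\rangle=\langle(B-B_r)\cdot V\rangle-\langle U\dv_xB_r\rangle+\langle B_r\cdot D_yU\rangle ,
$$
and $|D_yU|\leq2W/r$ by \eqref{slope}. Therefore
$$
|\langle B\cdot V\rangle|\leq\frac{c\delta^kH(\lambda)}\lambda\Big\langle|V|+\frac{1+s}rW\Big\rangle .
$$
We insert this into \eqref{i2} and divide by $\delta^{k-1}H(\lambda)/\lambda$, which is at least $r_1$. For large $N_*$, the finite term $c\delta\langle|V|\rangle$ is absorbed on the left.
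\end{proof}

\begin{lemma}\label{lem:int}
Under \eqref{adm} and \eqref{bl}, the function $\Ei$ satisfies \eqref{decay}, with a constant independent of $\lambda_*$.
\end{lemma}
\begin{proof}
Fix $(y,t)$ and apply Lemma \ref{lem:poin} with $\psi(x')=K(v(y+rx')-\bar v(y))$ and $\zeta=D\bar v(y)/\lambda$. Then $J$ corresponds to $r|V|$. By \eqref{bal}, either sign may be used to compute $\Theta(y)$, so that
$$
\Theta(y)\leq cN^n\Big(r^n+r\int_{\mr^n}|V|\,dx\Big)+\frac1N\int_{\mr^n}sW\,dx .
$$
We integrate in $(y,t)$. Since $N^n\delta=1/N$ and $N\leq K$, Lemma \ref{lem:en} and \eqref{Z} give
$$
Z\leq\Gamma+\frac cN\langle(1+s)W\rangle=\Gamma+\frac{2c}N(Z-\lambda Z').
$$
For large $N_*$ it follows that $\lambda Z'\leq-\frac Nc(Z-\Gamma)$. As $\Gamma$ does not depend on $\lambda$,
\begin{equation}\label{i3}
Z(\lambda_1)\leq\Gamma+(\lambda_0/\lambda_1)^{N/c}Z(\lambda_0).
\end{equation}

It remains to compare $Z$ with $\Ei$. For all $x,x'\in\mt$ we have
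$$
v(x)-v(x')\leq\Ei(\lambda_0)+\lambda_0\dist_\mt(x,x')+1/K .
$$
This holds by definition if both points lie in $\Omega'$, and by \eqref{cone} otherwise. Since $r\leq1$, summing the kernel over the lattice gives
$$
P_\pm(y)\leq c\int_\mt e^{\pm Kv(x)-\dist_\mt(x,y)/r}dx .
$$
We multiply these two bounds at $\lambda=\lambda_0$ and use the triangle inequality. This shows that $Z(\lambda_0)\leq ce^{K\Ei(\lambda_0)/2}$.

Now let $\lambda=\lambda_1$, and let $\Ei(\lambda_1)$ be attained at $x_1,x_2,t_*$. For $(y,t)\in Q(x_1,t_*)$, restrict the integrals defining $P_+$ and $P_-$ to $\Omega\cap B_{\rho_*}(x_1)$ and $\Omega\cap B_{\rho_*}(x_2)$, respectively. By \eqref{cell} and $|v-u|\leq1/K$,
$$
P_+(y,t)\geq\Gamma^{-1}e^{Ku(x_1,t_*)},\qquad P_-(y,t)\geq\Gamma^{-1}e^{-Ku(x_2,t_*)-K\lambda_1|x_1-x_2|}.
$$
Hence $Z(\lambda_1)\geq\Gamma^{-1}e^{K\Ei(\lambda_1)/2}$. We insert both comparisons into \eqref{i3} and take logarithms.
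\end{proof}

\section{\bf Counterexamples}\label{s5}
\subsection{\bf Linear growth}
Define $F_\mu$ by $F_\mu(0)=0$ and $F_\mu'(s)=1-(1+s)^{1-\mu}$. Then $a(x)F_\mu(|\xi|)$ satisfies \eqref{lin} for every positive $a\in C^{0,\alpha}(\overline\Omega)$. The first example adapts the one-dimensional construction of \cite{GMS}; see also \cite{Bil}.

\begin{lemma}\label{lem:ex1}
If $\mu>1+\alpha$, then there are smooth $\Omega$ and $g$ and a positive $a\in C^{0,\alpha}(\overline\Omega)$ such that $\int_\Omega aF_\mu(|Dw|)\,dx$ has no minimizer in $g+W_0^{1,1}(\Omega)$.
\end{lemma}
\begin{proof}
Write $\rho=|x|$. Take $\Omega=\{1<\rho<2\}$ and $a=\rho^{1-n}(1+(\rho-1)^\alpha)$, with $g=0$ for $\rho=1$ and $g=g_0>0$ for $\rho=2$. A minimizer $u$ is unique, hence radial. By the Euler--Lagrange equation, $(1+(\rho-1)^\alpha)F_\mu'(|u'|)$ is constant. Since $F'_\mu<1$, letting $\rho\to1$ shows that the constant is at most $1$. Thus $(1+|u'|)^{1-\mu}\geq\frac12(\rho-1)^\alpha$, and
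$$
g_0\leq\int_1^2\big(2(\rho-1)^{-\alpha}\big)^{\frac1{\mu-1}}d\rho<\infty .
$$
This fails for large $g_0$.
\end{proof}

The second example follows Serrin's method for proving nonexistence \cite{Serrin}.

\begin{lemma}\label{lem:ex2}
If $\mu>1+\frac{2\beta}{1+\beta}$, then there are a $C^{1,\beta}$ domain $\Omega$ and a smooth $g$ such that $\int_\Omega F_\mu(|Dw|)\,dx$ has no Lipschitz minimizer in $g+W_0^{1,1}(\Omega)$.
\end{lemma}
\begin{proof}
Choose $\tau>0$ with $1/\tau\in\mathbb N$ and $(1+\beta)\mu>1+3\beta+\tau$. For $x'\in\mr^{n-1}$ and $s\geq0$ let
$$
\varrho=(|x'|^2+s^{2/\tau})^{1/2},\qquad Y=s\varrho^{1+\beta},\qquad X=Y-|x'|^{1+\beta}.
$$
The function $Y$ is smooth away from the origin, and $Y_s\geq\varrho^{1+\beta}$. Homogeneity under $(x',s)\mapsto(lx',l^\tau s)$ gives $|D_{x'}^i\partial_s^jY|\leq c\varrho^{1+\beta+\tau-i-j\tau}$.

On $G=\{x_n\geq-|x'|^{1+\beta}\}$ define $w\geq0$ by $X(x',w(x))=x_n$. Then $w$ is continuous and vanishes on $\partial G$. In the interior it is a smooth function of $x'$ and $x_n+|x'|^{1+\beta}$, so it belongs to $C^1\cap W^{2,1}_{\rm loc}$. Moreover,
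\begin{equation}\label{cusp}
w(0,x_n)=x_n^{\tau/(1+\beta+\tau)} .
\end{equation}
Differentiating the defining relation, we find $Dw=(-D_{x'}X,1)/X_s$ and, near the origin, $|Dw|\approx\varrho^{-1-\beta}$ and
$$
|D^2w|\leq c\Big(\frac{|D_{x'}^2X|}{X_s}+\frac{|D_{x'}X_s|}{X_s^2}+\frac{|X_{ss}|}{X_s^3}\Big)\leq c|x'|^{\beta-1}\varrho^{-1-3\beta-\tau}.
$$
By the choice of $\tau$, $F_\mu''(|Dw|)|D^2w|=o(|x'|^{\beta-1})$ as $x\to0$. The level sets of $w$ are the graphs of $X(\cdot,s)$, and so
$$
\dv\frac{Dw}{|Dw|}=-\dv_{x'}\frac{D_{x'}X}{\sqrt{1+|D_{x'}X|^2}}=\big((1+\beta)(n-2+\beta)+o(1)\big)|x'|^{\beta-1}.
$$
Since $F_\mu'(|Dw|)\to1$, there is $\rho_0>0$ such that $\dv(F'_\mu(|Dw|)Dw/|Dw|)\geq0$ in the interior of $G\cap B_{\rho_0}$.

Take a $C^{1,\beta}$ domain $\Omega\subset G\cap B_{\rho_0}$ which coincides with the interior of $G$ near the origin. Let $g=C|x|^2$ on $\overline\Omega$, with $C$ so large that $g\geq w$ on $\partial\Omega$. Suppose that $u$ is a Lipschitz minimizer. For $\eta>0$, the function $(w-u-\eta)_+$ is Lipschitz with compact support in $\Omega$. Testing with it and using strict monotonicity, we get $w\leq u+\eta$. Hence $w\leq u$, which contradicts \eqref{cusp} and $u(0)=0$.
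\end{proof}

\subsection{\bf Self-similar blow-up}

\begin{lemma}\label{lem:ex3}
Let $p,q,\alpha,\gamma$ be as in Theorem \ref{thmD}. On $[-1,1]\times[0,T)$ there are a bounded $a\geq0$, uniformly $\alpha$-H\"older continuous in $y$, and a smooth solution of
$$
w_t=\partial_y\big(w_y^{p-1}+a\,w_y^{q-1}\big),\qquad w_y>0,
$$
with $[w]_\gamma<\infty$ and $w_y\in L^q\setminus L^\infty$. The functions $w_t$, $w_y$ and $w_{yy}$ are bounded outside every neighborhood of the point $(y,t)=(0,T)$.
\end{lemma}
\begin{proof}
Let $b=(1-\gamma)(p-1)$, $f(y)=(1+y^2)^{-b/2}$ and $P(y)=-\int_0^1s^{-\gamma}f''(sy)\,ds$. Then $P$ is smooth and even, $P(0)>0$ and $yP'+(1-\gamma)P=-f''$. For $y>0$,
$$
y^{1-\gamma}P(y)=-y^{-\gamma}f'(y)-\gamma\int_0^ys^{-\gamma-1}f'(s)\,ds .
$$
This is positive and has a finite positive limit at infinity. Hence $P\approx(1+|y|)^{\gamma-1}$ and $|P'|\leq c(1+|y|)^{\gamma-2}$.

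For $R\geq1$, define an odd function $U$ and an even function $J$ by
$$
U'(y)=P(y)-2R^{-2}P(y/R),\qquad J(y)=2f(y/R)-f(y).
$$
Since $P(y/R)\leq cR^{1-\gamma}P(y)$, we can fix $R$ so large that $U'\approx P$. Also $J\approx f$. The equation for $P$ gives $yU''+(1-\gamma)U'=J''$, and hence $yU'-\gamma U=J'$. Choose $C_0$ so large that
$$
a_0\coloneqq\frac{C_0J-(U')^{p-1}}{(U')^{q-1}}\geq0 .
$$
As $(1-\gamma)(q-1)=b+\alpha$, we have $a_0\leq c(1+|y|)^\alpha$ and $|a_0'|\leq c(1+|y|)^{\alpha-1}$.

Let $\theta=1+\gamma+b$ and $l(t)=(C_0\theta(T-t))^{1/\theta}$, so that $-l'l^\gamma=C_0l^{-b}$. Set
$$
w=l^\gamma U(y/l),\qquad a=l^\alpha a_0(y/l).
$$
Then
$$
w_t=\partial_y\big(C_0l^{-b}J(y/l)\big),\qquad C_0l^{-b}J(y/l)=w_y^{p-1}+aw_y^{q-1}.
$$
The H\"older bounds follow from $|a_y|\leq c|y|^{\alpha-1}$ and $w_y\approx(|y|+l)^{\gamma-1}$. The latter function is unbounded, and it lies in $L^q$ because $(1-\gamma)q=b+\alpha+1-\gamma<1+\theta$. Finally, $|w_t|\leq c(|y|+l)^{-b-1}$ and $|w_{yy}|\leq c(|y|+l)^{\gamma-2}$.
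\end{proof}

\section{\bf Proof of the main results}\label{s6}
\subsection{\bf Iteration}\label{s61}
We return to the standing assumptions of Section \ref{s2}, and suppose that
\begin{equation}\label{both}
\text{either}\quad q\leq p+\alpha_*\qquad\text{or}\qquad q<p+\frac{\alpha_*}{1-\gamma}.
\end{equation}
Then $\sigma=0$ or $\sigma<\gamma/(1-\gamma)$, so we can fix $\vartheta\in(0,1)$ with $\sigma\leq\vartheta\gamma/(1-\gamma)$.

\begin{lemma}\label{lem:iter}
Let $E\in\{\Eb,\Ei\}$ and $b\geq1$. Suppose that $M\leq\Lambda^b$, and that \eqref{decay} holds with a constant $c_0$ whenever \eqref{adm} holds and $\lambda_0\geq\Lambda^\vartheta$. If $\Lambda\geq C(\data_\gamma,\gamma_0,b,c_0)$, then $E(\Lambda)=0$.
\end{lemma}
\begin{proof}
Let $N\geq N_*$ be a constant to be chosen, and assume $\Lambda\geq N$. For $j\geq0$ put
$$
N_j=2^jN,\qquad K_j=N_j^\kappa\Lambda^\sigma,\qquad\lambda_0=\Lambda^\vartheta,\qquad\log\frac{\lambda_{j+1}}{\lambda_j}=\frac{(1-\vartheta)\log\Lambda}{(j+1)(j+2)}.
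$$
Then $\lambda_j\nearrow\Lambda$, and $\lambda_j,\lambda_{j+1},N_j,K_j$ satisfy \eqref{adm}. Since $N_j\leq\Lambda^{j+1}$,
$$
c_0\log(MK_j\lambda_{j+1})\leq c_1(j+1)\log\Lambda
$$
with $c_1$ independent of $N$. We claim that, for every $j$,
\begin{equation}\label{ind}
K_jE(\lambda_j)\leq\frac{N_j}{c_0}\log\frac{\lambda_{j+1}}{\lambda_j}.
\end{equation}
If this holds for some $j$, then the first term in \eqref{decay} vanishes, and
\begin{equation}\label{ind2}
K_{j+1}E(\lambda_{j+1})\leq2^\kappa c_1(j+1)\log\Lambda .
\end{equation}
This implies \eqref{ind} for $j+1$, once $N$ is fixed so large that
$$
2^\kappa c_0c_1(j+1)(j+2)(j+3)\leq(1-\vartheta)2^{j+1}N\qquad\text{for all }j\geq0 .
$$
For $j=0$, Lemma \ref{lem:osc} and the choice of $\vartheta$ give
$$
K_0E(\lambda_0)\leq cN^\kappa\Lambda^{\sigma-\vartheta\gamma/(1-\gamma)}\leq cN^\kappa .
$$
Thus \eqref{ind} holds for $j=0$ when $\Lambda$ is large, and the claim follows. By \eqref{ind2}, $E(\Lambda)\leq E(\lambda_{j+1})\to0$.
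\end{proof}

\begin{lemma}\label{lem:main}
Under the standing assumptions and \eqref{both}, we have $[u]_1\leq c(\data_\gamma)$. The constant does not depend on $\gamma_0$, $M$ or $\varepsilon$.
\end{lemma}
\begin{proof}
We first show that there is $C=C(\data_\gamma,\gamma_0)$ such that
\begin{equation}\label{impl}
\Lambda\geq C\ \text{ and }\ M\leq\Lambda^{k+1}\qquad\Longrightarrow\qquad[u]_1\leq\Lambda .
\end{equation}
Let $\lambda_*=\Lambda^\vartheta/4$. For large $\Lambda$ we have $M\leq\lambda_*^{2(k+1)/\vartheta}$ and $\lambda_*^\vartheta\geq\lambda_{\rm b}$. Lemmas \ref{lem:bdry} and \ref{lem:iter}, the latter with $\lambda_*$ in place of $\Lambda$, give $\Eb(\lambda_*)=0$. Hence \eqref{bl} holds for all $\lambda_0\geq\Lambda^\vartheta$. Lemmas \ref{lem:int} and \ref{lem:iter} now give $\Ei(\Lambda)=0$, which proves \eqref{impl}.

Since $M<\infty$, it follows that $[u]_1<\infty$. We may therefore use \eqref{impl} again with $\gamma_0=1$, in which case $M\leq c(1+[u]_1)^k$. If $[u]_1$ exceeded a sufficiently large constant depending only on $\data_\gamma$, then $\Lambda=[u]_1/2$ would be admissible in \eqref{impl}. This is a contradiction.
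\end{proof}

\subsection{\bf Proof of Theorems \ref{thmA} and \ref{thmB}}
Theorem \ref{thmA} is Lemma \ref{lem:main} with $\varepsilon=0$ and $\gamma_0=\gamma$.

To prove Theorem \ref{thmB}, let $\varepsilon\in(0,1]$. The field $\Ae$ is monotone, has standard $k$-growth and satisfies $\Ae(z,\xi)\cdot\xi\geq\varepsilon|\xi|^k$. By the theory of monotone operators \cite[Chapter 2]{Lions}, the regularized problem has a weak solution $u_\varepsilon$. Testing with $(\pm u_\varepsilon-\|g\|_{L^\infty})_+$ gives $|u_\varepsilon|\leq\|g\|_{L^\infty}$. Moreover, $u_\varepsilon$ is H\"older continuous up to the boundary. For \eqref{par} this is Lemma \ref{lem:DiB}, and for \eqref{ell} it follows from $k>n$.

If $q\leq p+\alpha_*$, Lemma \ref{lem:main} with $\gamma=0$ yields
\begin{equation}\label{unif}
[u_\varepsilon]_1\leq c(\data).
\end{equation}
In the remaining case of (ii) we have $p>n$. Testing with $u_\varepsilon-g$ and using \eqref{str}$_2$, we get
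\begin{align*}
\frac1c\int_\Omega|Du_\varepsilon-Dg|^p\,dx-c&\leq-\int_\Omega\Ae(x,Dg)\cdot(Du_\varepsilon-Dg)\,dx\\
&\leq c\int_\Omega|Du_\varepsilon-Dg|\,dx .
\end{align*}
Morrey's inequality gives $[u_\varepsilon]_\gamma\leq c(\data)$ with $\gamma=1-n/p$. Since $\alpha_*/(1-\gamma)=\alpha_*p/n$, Lemma \ref{lem:main} again yields \eqref{unif}.

We test the difference of two regularized equations with $u_\varepsilon-u_{\varepsilon'}$. By \eqref{str}$_2$ and \eqref{unif},
$$
\iint_{\Omega_T}|Du_\varepsilon-Du_{\varepsilon'}|^k\,dz\leq c(\varepsilon+\varepsilon').
$$
For \eqref{par}, the same bound holds for $\sup_t\|(u_\varepsilon-u_{\varepsilon'})(\cdot,t)\|_{L^2}^2$. Hence $u_\varepsilon$ converges strongly to a weak solution $u$ with $[u]_1\leq c(\data)$. The same test, applied to two weak solutions, proves uniqueness. This proves (i) and (ii).

For (iii), let $R=1+\|Du\|_{L^\infty}$. Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$, and put
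$$
\mathcal B(x,\xi)=\eta\Big(\frac{|\xi|}{2R}\Big)\A(x,\xi)+C_1\Big(1-\eta\Big(\frac{|\xi|}R\Big)\Big)|\xi|^{p_0-2}\xi .
$$
For $|\xi|\leq2R$, the first term equals $\A$ and the second has a nonnegative Jacobian matrix. For $|\xi|\geq2R$, the second term equals $C_1|\xi|^{p_0-2}\xi$, while the Jacobian matrix of the first is bounded and vanishes for $|\xi|\geq4R$. Thus $\mathcal B$ satisfies the hypotheses of Lemma \ref{lem:Lie} when $C_1$ is large. Since $\mathcal B(x,Du)=\A(x,Du)$, we conclude that $u\in C^{1,\beta_0}(\overline\Omega)$. \qed

\subsection{\bf Proof of Theorems \ref{thmC} and \ref{thmD}}
Assume (a) in Theorem \ref{thmC}. Then $\A=\partial_\xi F$ satisfies \eqref{str} with $q=1$, $p=2-\mu\geq0$ and $k=2$, and it satisfies \eqref{locell} with $p_0=2$. Condition (a) is exactly $q\leq p+\alpha_*$. By convexity and the boundedness of $\partial_\xi F$, the minimizers in $g+W_0^{1,1}(\Omega)$ are precisely the weak solutions. Theorem \ref{thmB} therefore gives (b), uniqueness and the stated regularity. If (a) fails, then (b) fails by Lemma \ref{lem:ex1} or Lemma \ref{lem:ex2}.

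For Theorem \ref{thmD}, let $\Omega=\{1<|x|^n<3\}$, $y(x)=|x|^n-2$ and $j(x)=n|x|^{n-1}$. With $w$ and $a$ from Lemma \ref{lem:ex3}, set $u(x,t)=w(y(x),t)$ and
$$
\A(x,t,\xi)=j^{-p}|\xi|^{p-2}\xi+a(y(x),t)\,j^{-q}|\xi|^{q-2}\xi .
$$
This double phase field satisfies \eqref{str}, and
$$
\A(z,Du)=\big(w_y^{p-1}+aw_y^{q-1}\big)\frac{x}{j|x|}.
$$
The field $x/(j|x|)$ is divergence free and its scalar product with $Dy$ equals $1$. Hence $u_t=\dv\A(z,Du)$.

Let $g$ be the product of $u$ with a smooth cutoff function which equals $1$ near $\partial_{\rm par}\Omega_T$ and vanishes near $\{|x|^n=2\}\times\{T\}$. After extension in $x$, it satisfies \eqref{bd} with $\beta=1$. By Lemma \ref{lem:ex3}, $u$ is a weak solution to \eqref{par} with $[u]_\gamma<\infty$ and unbounded gradient. \qed

\end{document}
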